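\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\bt}{\mathbf t}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fq}{\mathfrak q}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Adj}{Adj}
\DeclareMathOperator{\tr}{tr}

\title{Quantum volumes of adjoint divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
From the small quantum cohomology ring of any smooth projective variety we construct a continuous, piecewise polynomial function on the cone of adjoint divisor classes. It extends the top self-intersection of ample classes, is unchanged by bulk deformations, and is birationally invariant. The proofs rest on an inequality obtained from quantum $K$-theory at $p$-th roots of unity. We show that this function is the volume along the minimal model program with scaling, through any number of flips, if the singularities that appear satisfy a local non-vanishing condition. The condition holds for smooth models and for terminal singularities resolved by a smooth, relatively anti-ample divisor.
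\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $X$ be a smooth complex projective variety of dimension $n$ and let $\omega$ be an ample $\RR$-divisor class. As $t$ grows, $L_t=\omega+tK_X$ may leave the ample cone. The minimal model program with scaling \cite{BCHM} then produces varieties
\begin{equation}\label{e:mmp}
X=X_0\dashrightarrow X_1\dashrightarrow X_2\dashrightarrow\cdots
\end{equation}
and times $0=t_0<t_1<\cdots$ such that $X_i$ is the ample model of $L_t$ for $t_i<t<t_{i+1}$, as long as $L_t$ is big. On this interval $\vol(L_t)$ is the top self-intersection of $L_t$ on $X_i$. For $i=0$ it is computed in the cohomology ring of $X$. Since the steps of \eqref{e:mmp} contract rational curves, one hopes to compute it for all $i$ in the quantum cohomology ring of $X$.

\subsection{Earlier work}
A comparison of quantum connections yields intersection numbers only if it respects the pairings. Shoemaker \cite{Sh} introduced narrow quantum $D$-modules in order to have such comparisons for non-compact targets, with crepant transformations and extremal transitions in view. The oldest example is a threefold flop, where the quantum corrections account for the change in the cubic form \cite{Mo}.

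For maps which are not crepant, the eigenvalues of quantum multiplication by $c_1$ become relevant. Gonz\'alez and Woodward \cite{GW} related them to the steps of the toric minimal model program. Iritani \cite{Ir1} decomposed the quantum $D$-module of a smooth blowup together with its pairing, and Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY} derived birational invariants from the resulting spectral decompositions. These describe a blowup using the \emph{big} quantum cohomology of its base. Partial results on the symplectic invariance of the Kodaira dimension of threefolds appear in \cite{Wu1}.

\subsection{Results}
We consider three questions.
\begin{enumerate}
\item Does small quantum cohomology extend the function $L\mapsto L^n$ beyond the ample cone in a canonical way?
\item How does the extension behave under birational maps?
\item Is it the volume?
\end{enumerate}
We answer the first two for all smooth projective varieties, and the third under a hypothesis on singularities.

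Let $\Adj(X)\subset N^1(X)_\RR$ be the open convex cone of classes $\omega+tK_X$ with $\omega$ ample and $t>0$. It contains the ample cone. Let $QH(X,\omega)$ be the even small quantum cohomology over the universal Novikov field, where a curve class $\beta$ is weighted by $T^{\omega\cdot\beta}$. Put two eigenvalues of $c_1\star$ in the same \emph{cluster} if their difference has valuation greater than $t$. Each cluster $c$ gives an idempotent $e_c$. Let $\lambda_c$ be the mean eigenvalue of $L_t\star$ on $e_c\star QH(X,\omega)$.

\begin{theo}[Theorem~\ref{t:V}]\label{t:A}
There is a continuous function $V_X\colon\Adj(X)\to\CC$, which is a homogeneous polynomial of degree $n$ on each cell of a locally finite rational polyhedral decomposition, with the following property. For every ample $\omega$ and all but countably many $t>0$,
\[
\sum_c\int_X e_c\star(L_t-\lambda_c)^{\star n}=V_X(L_t)+(\text{positive powers of }T).
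\]
For ample $L$ one has $V_X(L)=L^n$. Homogeneous bulk deformations of positive valuation give the same function.
\end{theo}

We call $V_X$ the \emph{quantum volume}. The idempotents $e_c$ usually contain negative powers of $T$, so the absence of such powers on the right is part of the assertion.

\begin{theo}[Theorem~\ref{t:bir}]\label{t:B}
Let $X$ and $X'$ be smooth projective varieties which are birational over a projective variety $Z$, with structure maps $f$ and $f'$. For $A$ ample on $Z$ and $t>0$,
\[
V_X(f^*A+tK_X)=V_{X'}(f'^*A+tK_{X'}),
\]
where values on the boundary of the adjoint cone are defined as limits.
\end{theo}

In Definition~\ref{d:vis} we call a variety \emph{visible} if the relative canonical class of a resolution is detected by one-point descendants of contracted curves. Smooth varieties are visible. So are terminal varieties with a resolution whose exceptional locus is a smooth, relatively anti-ample divisor (Proposition~\ref{p:ex}).

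\begin{theo}[Theorem~\ref{t:vol}]\label{t:C}
If $X_1,\dots,X_k$ in \eqref{e:mmp} are visible, then $V_X(L_t)=\vol(L_t)$ for $0<t<t_{k+1}$.
\end{theo}

Nothing is assumed about the shape of the flips or about the varieties onto which their exceptional loci contract. We expect every terminal variety to be visible, which would give $V_X=\vol$ on all big adjoint classes. We do not prove this.

The main tool is Theorem~\ref{t:key}, which bounds the leading term of an element of quantum cohomology by its order of vanishing near the spectrum. The use of $p$-curvature to bound nilpotence goes back to Katz \cite{Ka}. For quantum connections of monotone manifolds it has been developed by means of quantum Steenrod operations \cite{Ch,PS}, and Bai and Lee \cite{BL} studied the analogous operations for quasimaps at roots of unity. Blowups destroy monotonicity, so we use instead the adelic characterization of quantum $K$-theory due to Givental and Tonita \cite{GT,Gi}.

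\subsection{Applications}
The left side of the formula in Theorem~\ref{t:A} is a symplectic invariant, and it is a polynomial in $t$ while the clusters do not change. A set of $b$ points in an ultrametric space has at most $b-1$ distinct nonzero distances. This gives the following.

\begin{coro}
Let $b=\dim H^{\rm even}(X)$.
\begin{enumerate}
\item The function $t\mapsto V_X(\omega+tK_X)$ has at most $b-1$ breakpoints. It depends only on the symplectic manifold defined by a K\"ahler form of class $\omega$. The same holds for $\vol(\omega+tK_X)$ in the range covered by Theorem~\ref{t:C}.
\item The number $V_X(K_X)=\lim_{t\to\infty}t^{-n}V_X(\omega+tK_X)$ is both a birational invariant of $X$ and an invariant of this symplectic manifold.
\end{enumerate}
\end{coro}

Birational invariance in (2) is the case of Theorem~\ref{t:B} in which $Z$ is a point.

\section{Charts and clusters}
Write $H=\bigoplus_{k=0}^nH^k$ with $H^k=H^{2k}(X;\CC)$, and let $\pt\in H^n$ be the point class. Let $N_1$ be the lattice of curve classes modulo numerical equivalence.

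\begin{defi}
A \emph{chart} for $X$ consists of the following data.
\begin{itemize}
\item A lattice $\Gamma$ with homomorphisms $\deg\colon\Gamma\to\ZZ$ and $\iota\colon N_1\to\Gamma$ such that $\deg\iota\beta=-K_X\cdot\beta$. For $\xi\in\Gamma^\vee_\CC$ we write $D_\xi$ for the divisor class $\iota^*\xi$.
\item An open convex cone $W\subset\Gamma^\vee_\RR$ such that $D_w$ is ample for $w\in W$.
\item A series $\tau=\sum_{m\in\Gamma}\tau_mQ^m$ with $\tau_m\in H^{1-\deg m}$ and no $H^0$-component. Each $w\in W$ is required to be positive on the support of $\tau$, with finite sublevel sets.
\end{itemize}
The \emph{standard chart} has $\Gamma=N_1$ and $\tau=0$, and $W$ is the ample cone.
\end{defi}

Let $\star$ be the big quantum product at $\tau$, with $\beta$ weighted by $Q^{\iota\beta}$. It is homogeneous when $Q^m$ has degree $\deg m$. Its structure constants are supported on the monoid $\Gamma_+$ generated by the effective classes and the support of $\tau$. Put
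\[
\partial_\xi Q^m=\xi(m)Q^m,\qquad h_\xi=D_\xi+\partial_\xi\tau,\qquad \nabla_\xi=z\partial_\xi+h_\xi\star,\qquad \fE=h_{\deg}.
\]
The operators $\nabla_\xi$ commute. Two-point descendants define a fundamental solution $S=S_\tau(z)=1+O(Q)$, homogeneous of degree zero when $\deg z=1$, with
\[
S\nabla_\xi=(z\partial_\xi+D_\xi\cup)S,\qquad \int_XS(z)a\cup S(-z)a'=\int_Xa\cup a'.
\]
For $\alpha\in H$, the series
\[
\Phi_\alpha=S^{-1}(\alpha\,\cup)S
\]
has constant term $\alpha\,\cup$ and commutes with every $\nabla_\xi$.

Let $\Omega=W-\RR_{>0}\deg$. If $\ell=w-t\deg$, then $D_\ell=D_w+tK_X$. Call $\ell\in\Omega$ \emph{generic} if it is injective on $\Gamma$. In that case we always choose the expression $\ell=w-t\deg$ so that $w$ is injective and
\begin{equation}\label{e:irr}
t\notin w(\Gamma_\QQ).
\end{equation}
This excludes countably many $t$. Let $\Lambda$ be the completion of $\CC[\Gamma]$ for the valuation $v(Q^m)=w(m)$. It is a field, and its algebraic closure $\overline\Lambda$ is obtained by adjoining roots of monomials. Let $\mathcal A=(H\otimes\overline\Lambda,\star)$. Modulo terms of positive valuation, $\star$ is the cup product and $h_\xi$ is $D_\xi$.

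For a nonzero idempotent $e\in\mathcal A$, put $\lambda_e(\xi)=\tr(e\star h_\xi\star)/\tr(e\star)$ and $u_e=\lambda_e(\deg)$.

\begin{lemma}\label{l:du}
The element $u_e$ is homogeneous of degree one, and $\lambda_e(\xi)=\partial_\xi u_e$.
\end{lemma}
\begin{proof}
The grading is a derivation of $\mathcal A$, so it kills $e$. Hence $\lambda_e(\xi)$ has degree one. The derivative of the projector $e\star$ is off-diagonal with respect to $e\star$, whereas $h_\eta\star$ is block diagonal. So $\partial_\xi\tr(e\star h_\eta\star)=\tr((e\star)\,\partial_\xi(h_\eta\star))$. By flatness this is symmetric in $\xi$ and $\eta$. Take $\eta=\deg$.
\end{proof}

\begin{defi}
A \emph{cluster} is an equivalence class of eigenvalues of $\fE\star$ for the relation $v(u-u')>t$. Let $e_c$ be the idempotent of a cluster $c$, and abbreviate $\lambda_c=\lambda_{e_c}$ and $u_c=u_{e_c}$. Put
\[
\tilde h_\xi=h_\xi-\sum_c\lambda_c(\xi)e_c .
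\]
Define $P_\ell(\xi_1,\dots,\xi_n)$ to be the coefficient of $Q^0$ in $\int_X\tilde h_{\xi_1}\star\cdots\star\tilde h_{\xi_n}$, and set $V(\ell)=P_\ell(\ell,\dots,\ell)$.
\end{defi}

On scalars of degree $d$, the valuations defined by $w$ and by $\ell$ differ by $td$. These notions therefore depend only on $\ell$. Adding an $H^0$-component to $\tau$ would change neither the clusters nor $\tilde h_\xi$.

\section{The quantum connection at a root of unity}
In this section we approximate $\exp(-\nabla_\xi)$ by $p$-integral difference operators whose $p$-th powers are known exactly.

Fix a chart, any $w\in W$, and $t>0$. For a prime $p$ let $\zeta$ be a primitive $p$-th root of unity and $\mathcal O=\ZZ_p[\zeta]$. We specialize $z$ to a uniformizer of $\mathcal O$ with $\zeta\equiv\sum_{j<p}(-z)^j/j!$ modulo $z^p$. Series with $p$-adic coefficients carry the Gauss valuation with
\[
v(Q^m)=w(m),\qquad v(z)=t,\qquad v(p)=(p-1)t.
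\]
Matrices are written in a homogeneous integral basis of $H$. Let $\Psi$ be the operation which replaces $Q^m$ by $Q^{pm}$ and multiplies $H^k$ by $p^k$. It acts on matrices by substitution and conjugation.

\begin{prop}\label{p:root}
Fix $M>0$ and a finite subset of $\CC^*$. For infinitely many $p$ there is an isomorphism $\CC\cong\overline\QQ_p$ which sends this subset into $\ZZ_p^*$, and there are operators $T_\xi=A_\xi\zeta^{\partial_\xi}$ for $\xi\in\Gamma^\vee$, with the following properties.
\begin{enumerate}
\item[(a)] The matrices $A_\xi$ have entries in $\mathcal O[[\Gamma_+]]$, and $T_{\xi+\eta}=T_\xi T_\eta$. Moreover $T_\xi\equiv\exp(-\nabla_\xi)$ modulo terms of valuation at least $M$.
\item[(b)] $T_\xi^p=R^{-1}\Psi(\bar A_\xi)R$. Here the $\bar A_\xi$ are commuting matrices over $\ZZ_p[[\Gamma_+]]$ which agree with $\exp(-h_\xi\star)$ modulo monomials of weight at least $M$. The matrix $R$ is invertible over $\overline\QQ_p[[\Gamma_+]]$ and independent of $\xi$, and its constant term is cup product with a class.
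\end{enumerate}
\end{prop}

In (a), the exponential is truncated before $z$ is specialized.

\begin{proof}
We take $p$ large and identify $K^0(X)\otimes\ZZ_p$ with $H^{\rm even}(X;\ZZ_p)$ by the Chern character.

\emph{Step 1: the adelic characterization.} Adjoin a variable $s$, with Adams operations $\Psi^r(s)=s^r$ and $\Psi^r(Q^m)=Q^{rm}$. Let $\bt=\sum\bt_m(s)Q^m$ be a $K$-class over $\ZZ_p[[s]][[\Gamma_+]]$ with $\bt_0(0)=0$. Permutation-equivariant quantum $K$-theory \cite{Gi} has one input for each cycle length. We take the input $\bt$ for the lengths $1,p,p^2,\dots$ and zero for all others. Let $S^K(q)$ be the derivative of the $J$-function with respect to the input of length one. Its coefficients are rational functions of $q$, regular at $0$, with poles at roots of unity. We have $S^K(\infty)=1$, and the string equation gives
\begin{equation}\label{e:inf}
S^K(q)1=1-\bt q^{-1}+O(q^{-2}).
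\end{equation}
The Taylor coefficients of $S^K$ at $q=0$ are $\ZZ_p$-linear combinations of numbers $\frac1{k!}\sum_g\chi(g)$, where $\chi$ is a character of the symmetric group $S_k$ and $g$ runs over the elements of $p$-power order. By a theorem of Frobenius, these numbers are $p$-integral. By \cite[Theorem 2]{Gi}, applied to constant maps, $S^K|_{Q=0}$ is multiplication by
\[
E=\exp\sum_{j\ge0}\frac{\Psi^{p^j}(\bt_0)}{p^j(1-q^{p^j})}.
\]
Put $\tilde S=E^{-1}S^K$.

Differentiate the two conditions of \cite[Theorem 1]{Gi} with respect to the input of length one. The first shows that the columns of $S^K$ generate a tangent space of the fake cone near $q=1$. With $q=e^{-z}$, the fake cone is the cohomological cone multiplied by a characteristic class \cite{Co,GT}. This class is $e^{\kappa/z}$ times a unit regular in $z$, and $\kappa\in H^{\ge2}$ because the logarithm of the Todd series has no constant term. The second condition describes $S^K$ near the other roots of unity. Together they give, near every root of unity $\epsilon$, a factorization
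\begin{equation}\label{e:fact}
\tilde S=U_\epsilon B_\epsilon G_\epsilon .
\end{equation}
Here $G_\epsilon$ is regular and invertible at $\epsilon$, and $U_\epsilon=G_\epsilon^{-1}|_{Q=0}$ is multiplication by a class. The factor $B_\epsilon=1+O(Q)$ is as follows.
\begin{itemize}
\item $B_1=e^{-\tau'_0/z}S_{\tau'}(z)$ for some $\tau'=\sum\tau'_m(s)Q^m$, not necessarily homogeneous, with $\kappa+\tau'_0=\sum_jp^{-2j}\Psi^{p^j}(\bt_0)$.
\item If $\epsilon$ has order $r>1$, then $B_\epsilon$ is obtained from $\tilde S_r(q^{r^2})$ by applying $\Psi^r$ to $Q$, $s$ and $K^0(X)$. Here $\tilde S_r=\tilde S$ if $r$ is a power of $p$. Otherwise $\tilde S_r$ is the operator $S^K$ for zero input.
\end{itemize}
The exponent is $r^2$ because the local variable used in \cite{Gi} is $q^r$. Up to a characteristic class independent of $\bt$, the factor $U_\epsilon$ is $E^{-1}e^{\tau'_0/z}$, $E^{-1}\Psi^r(E)$ or $E^{-1}$, according as $r=1$, $r$ is a higher power of $p$, or neither.

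\emph{Step 2: removing $\kappa$.} Choose $\bt_0=s\kappa-s^pp^{-2}\Psi^p(\kappa)$. It is $p$-integral, and the sum above telescopes to give $\tau'_0=(s-1)\kappa$. We show that $s$ can be set equal to $1$.

Let $\mathbb T=\ZZ_p\langle s\rangle\otimes\overline\QQ_p$, where $\ZZ_p\langle s\rangle$ is the ring of power series whose coefficients tend to zero. Since $\Psi^{p^j}(\bt_0)$ is divisible by $p^{2j}$, the Taylor coefficients of every $U_\epsilon$ lie in $\mathbb T$. Suppose that the $\bt_m$ lie in $\mathbb T$. We claim that the same holds for $\tau'_m$ and for the coefficients of $Q^m$ in $\tilde S$ and $G_\epsilon$, and that $\tilde S_m$ has a denominator in $\ZZ[q]$.

We use induction on $w(m)$. Each coefficient of $B_1$ is polynomial in $\tau'_0$ by the dimension constraint. So \eqref{e:fact} expresses the principal part of $\tilde S_m$ at $\epsilon$ polynomially in terms of $U_\epsilon$ and data of smaller weight, apart from one summand $\tau'_m/(1-q)$ at $\epsilon=1$. The principal part is zero if the order of $\epsilon$ is large compared with $w(m)$. Now $\tilde S_m$ is the sum of its principal parts, and \eqref{e:inf} shows that $\tau'_m-\bt_m$ is determined by data of smaller weight. This proves the claim.

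For $0<w(m)<M$ we choose $\bt_m$ inductively so that $\tau'_m=\tau_m$. The other $\bt_m$ with $m\neq0$ are taken to be zero. This computation uses only roots of unity of bounded order, finitely many complex numbers independent of $p$, and a bounded number of Taylor coefficients of the regular parts of $\log E$. The last of these lie in $\ZZ_p\langle s\rangle$ once $p$ is large and the roots of unity lie in $\ZZ_p$. By Cassels' embedding theorem \cite{Ca}, for infinitely many $p$ all the nonzero complex numbers involved can be sent to $\ZZ_p^*$. Then $\bt$ is $p$-integral, as required in Step 1. For the same reason the truncation $G$ of $G_1$ at valuation $M$ is $p$-integral, with a $p$-integral inverse.

\emph{Step 3: the operators.} Put
\[
A_\xi(q)q^{\partial_\xi}=\tilde S^{-1}e^{-D_\xi}q^{\partial_\xi}\tilde S=(S^K)^{-1}e^{-D_\xi}q^{\partial_\xi}S^K.
\]
Near $q=1$, this is conjugate by $G_1$ to $\exp(-\nabla_\xi)$ for the parameter $\tau'$. Near a root of order $r$, the operator $e^{-D_\xi}q^{\partial_\xi}$ acts on the columns of $B_\epsilon$ as the transform under $\Psi^r$ of $\exp(-(z\partial_\xi+D_\xi)/r)$, and the latter preserves tangent spaces of the fake cone. So $A_\xi$ has no poles at roots of unity. Its expansion at $q=0$ is $p$-integral by Step 1. By Step 2, each coefficient of $A_\xi$ lies in $\ZZ_p\langle s\rangle[q^{\pm1}]$.

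Set $s=1$, which is compatible with $\Psi^p$. Then $\tau'$ agrees with $\tau$ below weight $M$. Put $T_\xi=A_\xi(\zeta)\zeta^{\partial_\xi}$ and $\bar A_\xi=A_\xi(1)$. The operator $q^{p\partial_\xi}$ multiplies $Q^{pm}$ by $q^{p^2\xi(m)}$, so \eqref{e:fact} gives
\[
(A_\xi(q)q^{\partial_\xi})^p=G_\zeta^{-1}\,\Psi(A_\xi)(q^{p^2})\,q^{p\partial_\xi}G_\zeta .
\]
At $q=\zeta$ this is the identity in (b). Finally, conjugate $T_\xi$ by $G$ and $\bar A_\xi$ by $G|_{z=0}$ to obtain the two congruences.
\end{proof}

\section{An inequality for leading terms}
Fix a generic $\ell=w-t\deg$ and a basis $\xi_1,\dots,\xi_r$ of $\Gamma^\vee$.

\begin{defi}
Let $k\in\RR$. An element $a\in\mathcal A$ has \emph{order at least $k$} if
\[
a=\sum_ce_c\star f_c(\tilde h_{\xi_1},\dots,\tilde h_{\xi_r})
\]
for polynomials $f_c=\sum_If_{c,I}\,y^I$ over $\overline\Lambda$ with $v(f_{c,I})+|I|t\ge kt$ for all $I$.
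\end{defi}

\begin{theo}\label{t:key}
Let $a\ne0$ have order at least $k$. Let $Q^ma_0$, with $a_0\in H$, be its leading term, and let $\alpha\in H^j$ be the nonzero component of $a_0$ of lowest degree. Then
\[
w(m)+jt\ge kt.
\]
If $m=0$ and $j=k$, then $\ell$ is bounded below on the support of $\Phi_\alpha$.
\end{theo}

\begin{proof}
We write $a$ approximately as a polynomial in the elements $\exp(-h_{\xi_i})$, evaluate the corresponding polynomial at the operators $T_{\xi_i}^p$, and estimate the result in two ways.

\emph{Step 1: approximation.} Put $x_i=\exp(-h_{\xi_i})\in\mathcal A$. For each cluster consider the polydisc with coordinates $X_1,\dots,X_r$ given by $v(X_i-e^{-\lambda_c(\xi_i)})\ge t$. By Lemma~\ref{l:du}, the joint eigenvalues of the $x_i$ on $e_c\star\mathcal A$ satisfy these inequalities strictly, and a general linear form maps the polydiscs to disjoint discs. On the polydisc of $c$, the function $f_c(-\log X_i-\lambda_c(\xi_i))$ has Gauss valuation at least $kt$.

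The indicator function of one disc in a finite disjoint union of discs is a uniform limit of polynomials. To see this, group the discs according to the largest distance between their centres. Iterating $y\mapsto3y^2-2y^3$ on a Lagrange polynomial separates the groups, and one concludes by induction within each group. So there is a polynomial $f$, with coefficients in $\CC[\Gamma_\QQ]$, which has Gauss valuation at least $kt$ on each polydisc, and for which $f(x)$ has the same leading term as $a$. Writing $f_I$ for its divided derivatives, we obtain:
\begin{equation}\label{e:spec}
\text{every eigenvalue of $f_I(x)\star$ has valuation at least $(k-|I|)t$.}
\end{equation}

\emph{Step 2: the shape of $T_\xi^p$.} Give $z$ the weight $t$. By \eqref{e:irr} the resulting weight on $\Gamma\times\ZZ$ is injective. The operators $z^{-1}\nabla_\xi$ commute with the total grading, so Lemma~\ref{l:HTL} applies. After adjoining roots of monomials, it gives a gauge transformation $g$ such that $g^{-1}\nabla_\xi g$ is a diagonal matrix up to an operator of valuation at least $t$. The diagonal entries have positive valuation, since $\nabla_\xi$ is topologically nilpotent. Choose $C\geq0$ with $v(g),v(g^{-1})\ge-C$.

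Take $M$ large and apply Proposition~\ref{p:root}. We include in the finite set all the nonzero coefficients of the truncated series used in this proof. We work over the ring $\mathbb B$ of series in the finitely many roots of monomials that are needed, with coefficients in a finite extension of $\QQ_p(\zeta)$, which converge for the Gauss valuation. This valuation is multiplicative. The operators $\zeta^{\partial_\xi}$ act on $\mathbb B$ because $p$ is large. After conjugation by a truncation of $g$,
\[
T_\xi=\theta_\xi+O(z),
\]
where $\theta_\xi$ is diagonal with unit entries and $O(z)$ denotes an operator of valuation at least $t$.

Group the diagonal positions into blocks on which the entries of each $\theta_\xi$ agree modulo $O(z)$. We may then take $\theta_\xi$ to be scalar on each block. Choose $\eta\in\Gamma^\vee$ so that the scalars of $\theta_\eta$ on different blocks differ by elements of valuation less than $t$. These differences are units of $\mathbb B$. By successive approximation, a gauge transformation congruent to $1$ makes $T_\eta$ block diagonal. An off-diagonal block $Y$ of any other $T_\xi$ then satisfies $(\theta_\eta'-\theta_\eta'')Y=O(z)Y$, where $\theta_\eta'$ and $\theta_\eta''$ are the two scalars. Hence $Y=0$.

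On one block, write $T_\xi=\theta_\xi(1+O(z))$. The second factor is semilinear for $\zeta^{\partial_\xi}$, and its $p$-th power is $1+O(z^p)$ because $v(pz)=pt$. Therefore $T_\xi^p$ is a scalar plus a matrix of valuation at least $pt$. If $\nu=(\nu_i)$ is a joint eigenvalue of the $T_{\xi_i}^p$ on this block, in a valued field containing $\mathbb B$, then
\begin{equation}\label{e:block}
v(T_{\xi_i}^p-\nu_i)\ge pt\quad\text{on the block.}
\end{equation}

\emph{Step 3: the two estimates.} Let
\[
F=\Psi(f)(T_{\xi_1}^p,\dots,T_{\xi_r}^p)=R^{-1}\Psi(f(\bar A))R.
\]
For large $M$, the bound \eqref{e:spec} also holds for $f_I(\bar A)$. It is a bound on the weights of the monomials in the coefficients of a characteristic polynomial, and these coefficients are $p$-integral. Applying $\Psi$ gives the characteristic polynomial of $\Psi(f_I)(T^p)$, of which $\Psi(f_I)(\nu)$ is a root. Hence $v(\Psi(f_I)(\nu))\ge p(k-|I|)t$. Taylor expansion at $\nu$ and \eqref{e:block} now give, in the original basis,
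\begin{equation}\label{e:F}
v(F)\ge pkt-2C .
\end{equation}
On the other hand, the constant term of $R$ commutes with cup products. So the term of $F$ of lowest weight in $Q$ is $Q^{pm}\,\Psi(a_0)\cup$, which has valuation $pw(m)+j(p-1)t$. Compare this with \eqref{e:F} and let $p\to\infty$. The inequality follows.

\emph{Step 4: the case $m=0$, $j=k$.} The matrix $F'=p^{-k}F$ has valuation at least $-2C$. Its constant term is $\alpha\,\cup$ modulo $p$. Fix $B>0$. For large $p$, the terms of $F'$ of weight at most $B$ are supported on $\Gamma_+$. Since $F'$ commutes with $T_\xi$, the valuation of $[\nabla_\xi,F']$ tends to infinity with $M$.

The equations $[\nabla_\xi,\Phi]=0$ determine the coefficient of $Q^{m'}$ in $\Phi$ from the earlier ones by inverting $z\xi(m')+\operatorname{ad}D_\xi$, for any $\xi$ with $\xi(m')\ne0$. Each inversion lowers valuations by at most $(2n+1)t$. Thus, for $M$ and $p$ large, $F'$ and $\Phi_\alpha$ agree in weights at most $B$ up to terms of nonnegative valuation. Each matrix entry of a coefficient of $\Phi_\alpha$ is a monomial in $z$, with a coefficient that we may assume to be zero or a $p$-adic unit. So all these terms have valuation at least $-2C$ already in characteristic zero. The constant $C$ does not depend on $B$. By homogeneity, the valuation of a term containing $Q^{m'}$ differs from $\ell(m')$ by at most $2nt$. This proves the last assertion.
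\end{proof}

\begin{coro}\label{c:curve}
Let $\ell$ be generic and let $\eta_1,\dots,\eta_n\in\Gamma^\vee_\CC$.
\begin{enumerate}
\item $\tilde h_{\eta_1}\star\cdots\star\tilde h_{\eta_n}=P_\ell(\eta_1,\dots,\eta_n)\,\pt$ modulo terms of positive valuation.
\item There is $\gamma\in H^{n-1}$ such that $P_\ell(\eta_1,\dots,\eta_{n-1},\xi)=D_\xi\cdot\gamma$ for all $\xi$, and such that $\ell$ is bounded below on the support of $\Phi_\gamma$.
\end{enumerate}
\end{coro}
\begin{proof}
By Theorem~\ref{t:key}, an element of order at least $k$ has valuation at least $(k-n)t$. An element of order at least $n$ is moreover a multiple of $\pt$ modulo positive valuation. This proves (1).

For (2), write $P_\ell=\sum_cP_c$ by inserting the idempotents $e_c$. It is enough to treat one nonzero $P_c$. Choose a scalar multiple $b$ of some $e_c\star\tilde h_\eta^{\star n}$ which equals $\pt$ modulo positive valuation. Put
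\[
a=e_c\star\tilde h_{\eta_1}\star\cdots\star\tilde h_{\eta_{n-1}},\qquad \mu=\int a\Big/\int b,\qquad a'=a-\mu b.
\]
We have $v(\mu)\ge-t$, and the inequality is strict by \eqref{e:irr}. So $a'$ has order at least $n-1$, and it has no $H^n$-component. By the theorem, $a'$ equals a class $\gamma\in H^{n-1}$ modulo positive valuation, and $\ell$ is bounded below on the support of $\Phi_\gamma$. Since $\int a'=0$,
\[
\int a\star\tilde h_\xi=\int a'\star h_\xi+\mu\int b\star\tilde h_\xi .
\]
The last term has positive valuation, because $b\star\tilde h_\xi$ has order at least $n+1$. The first term on the right equals $D_\xi\cdot\gamma$ modulo positive valuation.
\end{proof}

\section{The quantum volume}
\subsection{Walls}
Let $\Theta$ be multiplication by $\fE\otimes1-1\otimes\fE$ on $\mathcal A\otimes\mathcal A$. With $b=\dim H$, write
\[
\det(y-\Theta)=\sum_{m\in\Sigma}c_mQ^my^{b^2-\deg m},\qquad c_m\ne0.
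\]
The sets on which $\ell$ attains its minimum over $\Sigma$ at a single given element are the open cells of a locally finite rational polyhedral decomposition of $\Omega$.

On one cell, expand $(y-\Theta)^{-1}$ by inverting the determinant as a geometric series about its dominant term. The coefficient of $y^{-1}$, applied to $1\otimes1$, is $\sum_ce_c\otimes e_c$. This series is the same throughout the cell. Taking traces in the second factor gives $\sum_c\tr(e_c\star)e_c$ and $\sum_c\tr(e_c\star h_\xi\star)e_c$. The inverse of the former is a universal polynomial in it, since its eigenvalues lie in $\{1,\dots,b\}$. So $\tilde h_\xi$ and $P_\ell$ are constant on each cell, and $V$ is a polynomial there.

Suppose now that $\ell_0\in\Omega$ has kernel $\ZZ m_0$, with $\deg m_0=0$. Write $\Gamma=\Gamma_0\oplus\ZZ m_0$ and $x=Q^{m_0}$. The dominant part of the determinant has the form $Q^my^jd(x)$, with $d$ a Laurent polynomial. The same geometric series gives
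\begin{equation}\label{e:wall}
\tilde h_{\ell_0}^{\star n}=\sum_{m\in\Gamma_0}Q^ma_m(x),\qquad a_m\in H\otimes\CC(x).
\end{equation}
The quantum product converges for all nearby weights, so the poles of $a_m$ on $\PP^1$ have order $O(1+|\ell_0(m)|)$. We may therefore expand \eqref{e:wall} in a local parameter of small positive weight at any point of $\PP^1$. At $0$ and $\infty$ this gives the series belonging to the cells on the two sides of $\ell_0$. By homogeneity, $a_0=\rho(x)\,\pt$ for a rational function $\rho$.

\begin{lemma}\label{l:const}
The function $\rho$ is constant.
\end{lemma}
\begin{proof}
Write $\ell_0=w_0-t\deg$, with $w_0$ injective on $\Gamma_0$ and $t\notin w_0(\Gamma_\QQ)$. Apply Corollary~\ref{c:curve}(1) on both sides of $\ell_0$. It shows that $\rho$ is regular at $0$ and $\infty$, and that the other terms of \eqref{e:wall} have positive $w_0$-weight. We may assume $\rho\neq0$. To show that $\rho$ is regular at $c\in\CC^*$, we repeat Steps 1--3 of the proof of Theorem~\ref{t:key}, using a basis of $\Gamma_0^\vee$ and treating $x$ as a parameter. Note that $\deg$ and $\ell_0$ both lie in $(\Gamma_0^\vee)_\RR$.

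Carry out Step 1 for $a=\tilde h_{\ell_0}^{\star n}$ over the $w_0$-adic completion of $\CC(x)[\Gamma_0]$. After averaging over a Galois group and truncating, $f$ has coefficients in $\CC(x)[\Gamma_0]$. The bound \eqref{e:spec} is strict for $|I|\ne n$. For $|I|=n$ and a close enough approximation, the eigenvalues equal a fixed complex number modulo positive valuation. These finitely many strict inequalities persist when we put $x=c+s$ and give $s$ a small generic weight $\sigma<t/2$. Multiply $f$ by a polynomial $\delta(x)$ which clears its denominators, and let $e$ be the order of $\delta$ at $c$.

Apply Proposition~\ref{p:root} to the original chart with the weight $w_0$, taking $c$ to be a $p$-adic unit, and then substitute $x=c+s$. Step 2 is unchanged. In Step 3 we now have $\Psi(x-c)=x^p-c\equiv s^p$ modulo $p$, and this has valuation $p\sigma$. So \eqref{e:F} becomes $v(F)\ge p(e\sigma+nt)-2C$. The part of $F$ of lowest $w_0$-weight is $p^n\delta(x^p)\rho(x^p)\,\pt\,\cup$. Its valuation is $p\sigma(e+\operatorname{ord}_c\rho)+n(p-1)t$. Letting $p\to\infty$ gives $\operatorname{ord}_c\rho\ge0$.
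\end{proof}

\begin{prop}\label{p:cont}
The function $V$ extends continuously to $\Omega$, and $V(\ell)$ depends only on $D_\ell$.
\end{prop}
\begin{proof}
For continuity it is enough to compare two adjacent cells at a very general point $\ell_0$ of their common facet. Let $\ZZ m_0$ be the kernel of $\ell_0$. If $\deg m_0=0$, the two values are $\rho(0)$ and $\rho(\infty)$, and Lemma~\ref{l:const} applies.

Otherwise write $\ell_0=w-t\deg$ with $w$ injective. The points $\ell^\pm=w-(t\pm\varepsilon)\deg$ lie in the two cells and are generic for suitable small $\varepsilon$. Each cluster $c'$ for $\ell^+$ lies in a cluster $c$ for $\ell^-$, and $v(u_{c'}-u_c)\ge t$. The derivation $\partial_{\ell_0}$ kills any monomial of degree one and weight $t$. So Lemma~\ref{l:du} gives $v(\lambda_{c'}(\ell_0)-\lambda_c(\ell_0))>t+\varepsilon$ for small $\varepsilon$. The two versions of $\tilde h_{\ell_0}^{\star n}$ thus differ by an element of order greater than $n$ for $\ell^+$. By Theorem~\ref{t:key} it has positive valuation, so the constant terms agree.

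By Corollary~\ref{c:curve}(2), on each cell the derivative of $V$ vanishes in every direction $\xi$ with $D_\xi=0$. The second assertion follows, since $V$ is continuous and $\Omega$ is convex.
\end{proof}

\subsection{Independence of the chart}
\begin{lemma}\label{l:spec}
Suppose that $\Gamma=\Gamma_0\oplus\ZZ m_0$ with $\deg m_0=0$, and put $x=Q^{m_0}$.
\begin{enumerate}
\item Suppose that $\iota$ maps into $\Gamma_0$, that $x$ occurs in $\tau$ only with nonnegative exponents, and that $W\supset W_0\times\RR_{>0}$. Then the chart obtained by setting $x=0$, with cone $W_0$, gives the same function of $D_\ell$.
\item Suppose that $W$ meets the hyperplane $w(m_0)=0$. Then the chart obtained by setting $x=1$ gives the restriction of $V$ to this hyperplane.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Proposition~\ref{p:cont} we may take the weight of $x$ to be very large. The dominant term of $\det(y-\Theta)$ then does not involve $x$. So no term containing $x$ contributes to the constant term.

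(2) Substitute $x=e^s$. By the divisor equation this defines a chart with variables $Q^m$, for $m\in\Gamma_0$, and $s$. Its bulk parameter is $\tau|_{x=e^s}+sD$, where $D\cdot\beta$ is the $m_0$-coordinate of $\iota\beta$. Let $\ell_0$ have kernel $\ZZ m_0$ and give $s$ a small weight. Expanding \eqref{e:wall} at $x=1$ shows that the new chart gives the value $\rho(1)$. By Lemma~\ref{l:const} this is $V(\ell_0)$. Now set $s=0$ using (1), and conclude by continuity.
\end{proof}

\begin{theo}\label{t:V}
Let $V_X$ be the function $V$ of the standard chart. Every chart satisfies $V(\ell)=V_X(D_\ell)$, and the assertions of Theorem~\ref{t:A} hold.
\end{theo}
\begin{proof}
Adjoin a variable $x$ of degree zero and replace $\tau$ by $x\tau$. The weight of $x$ may be any number greater than $-v(\tau)$. By the two parts of Lemma~\ref{l:spec}, the parameters $\tau$ and $0$ give the same function. So assume $\tau=0$.

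For an integral divisor class $D$, replace $\iota$ by $(\iota,D)\colon N_1\to\Gamma\oplus\ZZ$. By Lemma~\ref{l:spec}(2) this does not change the function. After finitely many such steps $\iota$ is injective, and then the series defining $V$ are those of the standard chart.

If $L$ is ample and generic, there is only one cluster, and $\tilde h_L^{\star n}$ equals $L^n$ modulo monomials of positive $L$-degree. So $V_X(L)=L^n$. For the formula in Theorem~\ref{t:A}, take $\Gamma$ to be the image of $\beta\mapsto(\omega\cdot\beta,-K_X\cdot\beta)$ in $\RR\times\ZZ$. The form $\ell$ corresponding to $L_t$ is generic for all but countably many $t$. The substitution $Q^{\iota\beta}\mapsto T^{\omega\cdot\beta}$ is injective in each degree. The formula is therefore Corollary~\ref{c:curve}(1).
\end{proof}

\section{Birational invariance}
\subsection{Blowups}
Let $\varphi\colon Y\to X$ be the blowup of a smooth connected subvariety $Z$ of codimension $r\ge2$. Write $N_1(Y)=N_1(X)\oplus\ZZ$, and let $\fq$ be the Novikov variable of a line in a fibre. It has degree $r-1$.

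We use Iritani's decomposition \cite[Theorem 5.18]{Ir1}, see also \cite[\S2]{Ir2}, at $z=0$ and with zero bulk parameter on $Y$. It is an isomorphism
\[
(\mathsf I_X,\mathsf I_0,\dots,\mathsf I_{r-2})\colon H(Y)\longrightarrow H(X)\oplus H(Z)^{\oplus(r-1)}
\]
which preserves the pairings and intertwines the operators $h_\xi\star$ in all Novikov directions. On the right these operators are formed with bulk parameters $\tau$ and $\varsigma_j$. The Novikov monomial of a curve class $d$ in $Z$ is replaced by $Q^d\fq^{-c_1(N_{Z/X})\cdot d/(r-1)}$. All entries are homogeneous power series in the Novikov variables $Q$ of $X$, whose coefficients are Laurent polynomials in a root of $\fq$. At $Q=0$, modulo negative powers of $\fq$,
\[
\tau\equiv0,\qquad \mathsf I_X(1)\equiv1,\qquad \mathsf I_j(1)\equiv0,\qquad \varsigma_j\equiv c_j\fq^{1/(r-1)}+h_j .
\]
The constants $c_j$ are distinct and nonzero. The class $h_j$ is a multiple of $c_1(N_{Z/X})$, and it can be removed by rescaling $\fq^{1/(r-1)}$.

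\begin{prop}\label{p:blow}
For $\omega$ ample on $X$ and $t>0$,
\[
V_Y(\varphi^*\omega+tK_Y)=V_X(\omega+tK_X).
\]
\end{prop}
\begin{proof}
The class $\varphi^*\omega-\varepsilon K_Y$ is ample for small $\varepsilon>0$, so the left side is defined. Take a generic $\ell$ close to $\varphi^*\omega+tK_Y$. We can also write $\ell=w-t'\deg$ with $w$ close to $\varphi^*\omega$ and $w(\fq)<0$. By homogeneity, the exponent of $\fq$ in the coefficient of $Q^\beta$ is $O(1+\omega\cdot\beta)$. So all the series above converge for $w$, and their terms with $\beta\neq0$ have positive valuation. After we drop $H^0$-components and remove $h_j$, the parameters $\tau$ and $\varsigma_j$ define charts for $X$ and $Z$.

The eigenvalues of $\fE\star$ have positive valuation on $H(X)$. On the $j$-th copy of $H(Z)$ their leading term is $c_j\fq^{1/(r-1)}$. So each cluster of $Y$ is a cluster of one summand, and
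\[
\int_Y\tilde h_\ell^{\star n}=\int_X\tilde h_\ell^{\star n}\star \mathsf I_X(1)^{\star2}+\sum_j\int_Z\tilde h_\ell^{\star n}\star\mathsf I_j(1)^{\star2}.
\]
Since $n>\dim Z$, the terms on $Z$ have positive valuation by Theorem~\ref{t:key}. By Corollary~\ref{c:curve}(1) and Theorem~\ref{t:V}, the term on $X$ has constant term $V_X(\varphi_*\ell)$. Conclude by continuity.
\end{proof}

\subsection{Boundary values}
\begin{lemma}\label{l:lim}
Let $f\colon X\to Z$ be a morphism to a projective variety, let $A$ be an ample $\RR$-divisor on $Z$, and put $L=f^*A+tK_X$ with $t\ge0$. For $\eta\in\Adj(X)$, the limit
\[
V_X(L):=\lim_{\varepsilon\to0^+}V_X(L+\varepsilon\eta)
\]
exists and does not depend on $\eta$. For $t=0$ it equals $(f^*A)^n$.
\end{lemma}
\begin{proof}
In the standard chart, $\Sigma$ consists of effective classes with $0\le-K_X\cdot\beta\le b^2$. So $L$ takes only finitely many values on $\Sigma$ below any bound. Let $\eta$ range over a compact convex subset of $\Adj(X)$ with nonempty interior. These classes are uniformly bounded below on $\Sigma$, with uniformly finite sublevel sets. For small $\varepsilon$, a minimizer of $L+\varepsilon\eta$ on $\Sigma$ therefore minimizes $L$, and it minimizes $\eta$ among the minimizers of $L$. It follows that only finitely many cells meet the convex set swept out by $L+\varepsilon\eta$. So $V_X$ is Lipschitz on that set, which proves the first assertion. For the second, take $\eta$ ample.
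\end{proof}

\begin{theo}\label{t:bir}
For $t>0$, the number $V_X(f^*A+tK_X)$ depends only on $A$, $t$ and the birational class of $X$ over $Z$.
\end{theo}
\begin{proof}
In the weak factorization theorem \cite{AKMW}, each intermediate variety is projective over one of the two ends, and hence over $Z$. So it is enough to treat one smooth blowup $\varphi\colon Y\to X$. Take $\eta$ ample on $X$ and apply Proposition~\ref{p:blow} to $f^*A+\varepsilon\eta$. Since $\varphi^*\eta\in\Adj(Y)$, Lemma~\ref{l:lim} lets us pass to the limit on both sides.
\end{proof}

\section{The minimal model program}
For a smooth projective $n$-fold $Y$, a class $\gamma\in H^{n-1}(Y)$ and a curve class $\beta$ with $d=-K_Y\cdot\beta>0$, put
\[
g_\beta(\gamma)=\langle\gamma\psi^{d-1}\rangle^Y_{0,1,\beta}.
\]

\begin{defi}\label{d:vis}
A normal projective $\QQ$-Gorenstein variety $Z$ is \emph{visible} if it has a projective resolution $\pi\colon Y\to Z$, with an ample $\RR$-divisor $\eta$ on $Y$, satisfying the following condition. For every $\gamma$ with $K_{Y/Z}\cdot\gamma\ne0$, the numbers $(K_Y+\eta)\cdot\beta$ are unbounded below as $\beta$ ranges over the classes contracted by $\pi$ for which $g_\beta(\gamma)\ne0$.
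\end{defi}

A smooth variety is visible, with $Y=Z$.

\begin{lemma}\label{l:dead}
Let $Z$, $Y$ and $\eta$ be as in Definition~\ref{d:vis}. Let $B$ be nef on $Z$ and let $0<\varepsilon<s$. Then in a neighbourhood of $\pi^*B+sK_Y+\varepsilon\eta$, the function $V_Y$ is constant in the direction $K_{Y/Z}$.
\end{lemma}
\begin{proof}
Let $\ell$ be generic and close to this class. By Corollary~\ref{c:curve}(2), the derivative of $V_Y$ at $\ell$ in the direction $K_{Y/Z}$ is $nK_{Y/Z}\cdot\gamma$, for a class $\gamma$ such that $\ell$ is bounded below on the support of $\Phi_\gamma$. With $J(z)=S(z)1$ we have
\[
\int_Y\Phi_\gamma(\eta)=\int_Y\gamma\cup(z\partial_\eta+\eta)J(z)\cup J(-z).
\]
Discard the curve classes not contracted by $\pi$; this is a ring homomorphism. The $H^0$-component of $J$ then becomes $1$, because contracted curves miss a general point. So the coefficient of $Q^\beta$ in the displayed series is $z^{-d}(\eta\cdot\beta)g_\beta(\gamma)$. For effective contracted classes we have $\ell\cdot\beta\le s(K_Y+\eta)\cdot\beta$. Visibility now forces $K_{Y/Z}\cdot\gamma=0$.
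\end{proof}

\begin{theo}\label{t:vol}
If $X_1,\dots,X_k$ in \eqref{e:mmp} are visible, then $V_X(L_t)=\vol(L_t)$ for $0<t<t_{k+1}$.
\end{theo}
\begin{proof}
By continuity and induction on $k$, we may assume $t_k<t<t_{k+1}$ and $k\ge1$. For $1\le i\le k$ there are birational morphisms $X_{i-1}\to Z_i\leftarrow X_i$ such that $L_{t_i}$ is pulled back from an ample class $A_i$ on $Z_i$ \cite{BCHM}. By Theorem~\ref{t:bir}, the number
\[
v_i=V_Y(A_i+(t-t_i)K_Y)
\]
is the same for all projective resolutions $Y$ of $Z_i$. Taking $Y=X$ gives $v_1=V_X(L_t)$.

Choose $\pi\colon Y\to X_i$ and $\eta$ as in Definition~\ref{d:vis}, and write $L_s$ also for the class on $X_i$. Consider the segment
\begin{equation}\label{e:seg}
\pi^*L_s+(t-s)K_Y+\varepsilon\eta,\qquad t_i\le s\le\min(t_{i+1},\,t-2\varepsilon).
\end{equation}
It is parallel to $K_{Y/X_i}$, and $L_s$ is nef on $X_i$ throughout. By Lemma~\ref{l:dead}, $V_Y$ is constant on it. For $i<k$, letting $\varepsilon\to0$ gives $v_i=v_{i+1}$.

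For $i=k$, the endpoint of \eqref{e:seg} is $\pi^*L_t+\varepsilon(2K_{Y/X_k}+\eta)$, and $L_t$ is ample on $X_k$. The class $2K_{Y/X_k}+\eta+N\pi^*L_t$ lies in $\Adj(Y)$ for large $N$. By homogeneity of $V_Y$ and Lemma~\ref{l:lim}, the value at the endpoint tends to $(\pi^*L_t)^n$. Therefore $v_k=(\pi^*L_t)^n=\vol(L_t)$.
\end{proof}

\begin{prop}\label{p:ex}
Let $Z$ be a terminal projective variety with a resolution $\pi\colon Y\to Z$ whose exceptional locus is a smooth divisor $E$, such that $-E$ is $\pi$-ample. Then $Z$ is visible.
\end{prop}
\begin{proof}
Write $K_{Y/Z}=\sum\delta_iE_i$, where the $E_i$ are the components of $E$ and $\delta_i>0$. Then $-K_Y$ is $\pi$-ample. Choose $\eta$ so small that $-K_Y-\eta$ is $\pi$-ample. If $K_{Y/Z}\cdot\gamma\neq0$, then $E_i\cdot\gamma\ne0$ for some $i$. It is enough to find infinitely many contracted classes $\beta$ with $g_\beta(\gamma)\ne0$.

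Let $F$ be a connected component of a general fibre of $\pi|_{E_i}$, and put $N=\mathcal O(E_i)|_F$. By adjunction $K_F\equiv(\delta_i+1)N$, so $F$ is a Fano manifold. A contracted stable map of class $\beta$, with $k=-E_i\cdot\beta>0$, lies in a fibre of $\pi|_{E_i}$. The cycle $\mathrm{ev}_*(\psi^{d-1}\cap[\overline M_{0,1}(Y,\beta)]^{\rm vir})$ is therefore a multiple $c_\beta[E_i]$. The coefficient $c_\beta$ is computed at a general point of $E_i$, by the theory of $F$ twisted by the inverse Euler class of $N$.

By \cite{CCIT}, the $I$-function of this twisted theory has coefficients
\[
J_{F,\beta'}\prod_{j=0}^{k-1}(c_1(N)-jz).
\]
For $\beta'\ne0$ these are homogeneous of negative degree and divisible by $c_1(N)$, hence of order $z^{-2}$. So the mirror map is trivial, and
\[
c_\beta=(-1)^{k-1}(k-1)!\sum_{\beta'\mapsto\beta}\langle\pt\,\psi^{-K_F\cdot\beta'-2}\rangle^F_{0,1,\beta'}.
\]
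By \cite[Theorem 1.3]{Wu2}, the point descendants of a Fano manifold are nonnegative, and they are positive for classes of free curves that are birational onto their images. If $\dim F\ge2$, general very free curves give such classes of arbitrarily large degree. If $F=\PP^1$, the descendant in degree $e$ is $1/(e!)^2$. In both cases $g_\beta(\gamma)=c_\beta\,E_i\cdot\gamma$ is nonzero for infinitely many $\beta$.
\end{proof}

For example, the models $X_i$ may have ordinary double points, points of type $\frac12(1,\dots,1)$, or terminal cone points over any Fano manifold.

\section{Appendix: formal decomposition}
We need the Hukuhara--Turrittin--Levelt theorem for a valuation which is not discrete. The classical proof applies, and we include it for completeness.

Let $G$ be a lattice with an injective homomorphism $g\colon G\to\RR$, and let $\mathbb K$ be the corresponding completion of $\CC[G]$.

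\begin{lemma}\label{l:HTL}
Let $\mathcal D_\xi$, for $\xi\in G^\vee_\CC$, be a flat connection on a finite-dimensional $\mathbb K$-vector space. After replacing $G$ by $\frac1NG$, there is a basis in which
\[
\mathcal D_\xi=\partial_\xi+(\partial_\xi\phi)+C_\xi,
\]
where $\phi$ is a diagonal matrix of Laurent polynomials and $C_\xi$ is a constant matrix.
\end{lemma}
\begin{proof}
We first treat the single operator $\mathcal D_g$, by induction on the dimension. Subtract a scalar so that the trace of its matrix has nonnegative valuation. This property does not depend on the basis. A cyclic vector puts the matrix in companion form. Conjugating by the powers of a suitable root of a monomial, we bring it to the form $Q^m(B+B')$. Here $B$ is constant, $v(B')>0$, and either $m=0$, or $g(m)<0$ and $B$ is not nilpotent.

If $g(m)<0$, then $\tr B=0$, so $B$ has two distinct eigenvalues. Since $\partial_g$ does not lower valuations, successive approximation makes the operator block diagonal, and induction applies. If $m=0$, we remove the terms $Q^{m'}B_{m'}$ of $B'$ in order of weight. What remains are the finitely many components which map between generalized eigenspaces of $B$ whose eigenvalues differ by $g(m')$. Rescaling these eigenspaces by monomials makes the matrix constant. The terms of positive valuation in the subtracted scalar are removed by a scalar gauge transformation.

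We obtain $\mathcal D_g=\partial_g+(\partial_g\phi)+C$, where $\phi$ contains only monomials of negative weight and commutes with $C$. After a further rescaling, no two eigenvalues of $C$ on the same eigenspace of $\phi$ differ by $g(m')$ with $m'\ne0$. Comparing coefficients then shows that every $\mathbb K$-linear endomorphism commuting with $\mathcal D_g$ is constant. This applies to $\mathcal D_\xi-\partial_\xi-(\partial_\xi\phi)$.
\end{proof}

\end{document}
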